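\documentclass[a4paper, 11pt, reqno]{amsart}

\usepackage{amsmath, amssymb, amsthm, hyperref, enumerate}
\usepackage[capitalize]{cleveref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\wt}{\check{\mathbf{w}}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{mthm}{Theorem}
\newtheorem{mconj}{Conjecture}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\title{Fukaya--Seidel categories and quivers of plane curve singularities}
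\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that two isolated plane curve singularities have equivalent Fukaya--Seidel categories if and only if they have the same topological type. We also prove that the quivers of any two real Morsifications of topologically equivalent singularities are mutation equivalent. This was conjectured by Fomin--Pylyavskyy--Shustin--Thurston, who established it under extra hypotheses on the Morsifications. Both proofs project the curve to a line and apply Garside theory to the resulting braid.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Invariants built from a Morsification}

Let $f:(\C^2,0)\to(\C,0)$ be a germ with an isolated singularity, of Milnor number $\mu\geq1$. Its Fukaya--Seidel category $\F(f)$ \cite{SeidelBook}, which we take to be $\mathbb{Z}$-graded, $\C$-linear and closed under cones, is computed by choosing a Morsification and recording how its vanishing cycles meet. When $f$ is the Berglund--H\"ubsch transpose $\wt$ of a two-variable invertible polynomial $\w$, Habermann and Smith \cite{HS} found a choice for which the outcome is a simple quiver with relations. Extending work of Futaki--Ueda \cite{FU}, they deduced the mirror equivalence
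\begin{equation}
\label{eqHMS}
\F(\wt)\simeq\mathrm{mf}(\C^2,\Gamma_\w,\w)
\end{equation}
with the category of maximally-graded matrix factorisations.

This paper addresses two questions which lie behind such computations, for arbitrary curve singularities: how much of $f$ the category remembers, and how the quiver depends on the Morsification. Two germs have the same \emph{topological type} if their zero sets are related by a homeomorphism of $(\C^2,0)$, or equivalently if their links are isotopic. The answer to the first question is a Torelli theorem:

\begin{mthm}
\label{Thm1}
Two isolated plane curve singularities $f$ and $g$ have the same topological type if and only if $\F(f)$ and $\F(g)$ are equivalent as $\C$-linear triangulated categories.
\end{mthm}

The content is the `if' direction. Its decategorification is false: the Euler form of $\F(f)$ is the Seifert form of $f$, and Du Bois--Michel \cite{DM} found topologically distinct germs with isomorphic integral Seifert forms. Balke--Kaenders \cite{BK} and Leviant--Shustin \cite{LS} recovered the topological type from the Dynkin diagram of a real Morsification, which involves a preferred basis. \Cref{Thm1} makes no assumption about what the equivalence does to thimbles. Together with \eqref{eqHMS} it shows that the Berglund--H\"ubsch mirror is unique among curve singularities:

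\begin{cor}
Let $\w$ be a two-variable invertible polynomial and $g$ any isolated plane curve singularity. Then $\mathrm{mf}(\C^2,\Gamma_\w,\w)\simeq\F(g)$ if and only if $g$ has the topological type of $\wt$.\hfill$\qed$
\end{cor}

For the second question, suppose $f$ has real coefficients. A \emph{real Morsification} is a real deformation $f_t$ whose critical points, for small $t>0$, are all real and Morse, with all saddles on the zero level. The real zero set $D$ of $f_t$ in a Milnor disc is its \emph{divide} \cite{AC,GZ}. The \emph{regions} of $D$ are the complementary components which avoid the boundary of the disc, and we label them $\oplus$ or $\ominus$ by the sign of $f_t$. The quiver $Q(D)$ has a vertex for each region and a vertex $\bullet$ for each node. It has an arrow for each corner of a region and for each edge separating two regions, oriented by the rule $\bullet\to\oplus\to\ominus\to\bullet$. One topological type usually has many real forms and many divides, with different quivers. Fomin, Pylyavskyy, Shustin and Thurston predicted:

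\begin{mconj}[{\cite[Conjecture 5.5]{FPST}}]
\label{Conj}
The quivers of two real Morsifications are mutation equivalent if and only if the singularities have the same complex topological type.
\end{mconj}

Our second main result is the `if' direction:

\begin{mthm}
\label{Thm2}
Let $D$ and $D'$ be the divides of real Morsifications of two real germs with the same complex topological type. Then $Q(D)$ and $Q(D')$ are mutation equivalent.
\end{mthm}

The cluster algebra of a Morsification is therefore an invariant of the complex singularity. In \cite{FPST} this is proved for simple singularities. It is also proved there under two hypotheses, which the authors conjectured to be redundant: that both divides can be made scannable by triangle moves, and that the resulting braids are positive isotopic. We do not treat the `only if' direction of \cref{Conj}, which Casals \cite{Casals} has recently established for irreducible germs with malleable divides.

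\subsection{Proof outline}

Write $f$ as a monic polynomial of degree $m$ in $y$. As $x$ runs around a small circle the roots trace out a braid $\beta_f$ on $m$ strands.

For \cref{Thm1} we use the Morsification $f-\eps x$, in the spirit of Gabrielov's polar curve method \cite{Gab}. This presents the Milnor fibre as a disc with $\mu$ bands, one for each vanishing cycle, read off from $\beta_f$ written in Birman--Ko--Lee generators. By removing the bands one at a time we prove that the vanishing cycles are \emph{rigid}: they are determined up to diffeomorphism by the geometric intersection numbers throughout their Hurwitz orbit. These numbers are dimensions of morphism spaces in $\F(f)$. The classification of objects in Fukaya categories of surfaces \cite{HKK} then turns an equivalence of categories into a diffeomorphism of Milnor fibres which intertwines the monodromies.

For \cref{Thm2} the difficulty is that a real Morsification is not given by any construction, so little is known about the shape of $D$. We show by a three-dimensional argument that some vertical line must meet $D$ in $m$ points, where $m$ is now the multiplicity. This forces all branch points of the projection to be real, and lets us read off from $D$ a positive word conjugate to $\beta_f$ times a full twist. Closed chains of flags of this type form a cluster variety, independent of $D$. We construct an open torus in it from $D$, prove that this is a cluster torus, and identify its quiver with $Q(D)$.

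\subsection{Structure of the paper}

\Cref{Braids} collects the facts about braids needed for both results, and \cref{Torelli} proves \cref{Thm1}. The remainder is independent of \cref{Torelli}: we describe the shape of a divide in \cref{Divides}, construct cluster tori in \cref{Tori}, and prove \cref{Thm2} in \cref{Quiver}.

\section{Braids}
\label{Braids}

\subsection{The braid of a germ}

Braids are composed from left to right, and positive half twists are anticlockwise. We write $\sigma_i$ for the Artin generators of the braid group $\Br_m$, and $\Delta$ or $\Delta_m$ for the half twist on all strands.

After multiplying by a unit, let $f$ be a Weierstrass polynomial of degree $m$ in $y$. Its discriminant vanishes to order $\mu+m-1$ at $x=0$ \cite{Teissier}, and this is the exponent sum of $\beta_f$. We call the coordinates \emph{transverse} if $m$ is the multiplicity of $f$.

\begin{lem}
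\label{FullTwist}
In transverse coordinates the conjugacy class of $\beta_f$ depends only on the topological type, and contains the product of $\Delta^2$ with a positive braid.
\end{lem}
\begin{proof}
The conjugacy class is determined by the Puiseux exponents and orders of contact of the branches, which are topological invariants \cite{Wall}. The roots $y_i(x)$ have order at least $1$, and the $y_i/x$ trace out $\Delta^{-2}\beta_f$. The difference of any two of these has leading term $cx^e$ with $e\geq0$, so it is either nearly constant or turns anticlockwise. All crossings in a generic projection are therefore positive.
\end{proof}

\subsection{Two monoids}

Place the $m$ points at the vertices of a regular polygon. A \emph{band generator} is the positive half twist along a chord, and $\delta$ denotes anticlockwise rotation through $2\pi/m$, so that $\delta^m=\Delta^2$. Birman--Ko--Lee \cite{BKL} showed that the submonoid of $\Br_m$ generated by the bands has the following defining relations. Disjoint chords commute, and for vertices $s,q,q'$ in anticlockwise order we have
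\begin{equation}
\label{eqBKL}
b_{sq}\,b_{sq'}=b_{qq'}\,b_{sq}.
\end{equation}
This monoid contains the $\sigma_i$. Every band divides $\delta$, and conjugation by $\delta$ permutes the bands.

\begin{lem}
\label{Garside}
\begin{enumerate}[(i)]
\item Let $\gamma$ and $\gamma'$ be conjugate positive words in the $\sigma_i$, with $\gamma'$ divisible by $\Delta$. Then they are related by braid relations and cyclic rotations.
\item Let $P$ be a word in the bands such that $P\delta$ is conjugate to an element of the band monoid divisible by $\delta^k$. Then band relations and the moves $bP'\mapsto P'(\delta b\delta^{-1})$ transform $P$ into a word ending in $\delta^{k-1}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\Omega$ be $\Delta$ or $\delta$ respectively. Call its divisors simple, and let $\inf a$ be the largest power of $\Omega$ dividing $a$. \emph{Cycling} is conjugation by a certain simple left divisor of $a\Omega^{-\inf a}$. It never decreases $\inf$, and its iterates reach the maximum of $\inf$ on the conjugacy class \cite{EM,BKL}. Cycling $P\delta$ is a composite of the moves in (ii), which proves (ii).

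Cycling a positive braid is a rotation of some word for it, so in (i) we may assume $\inf\gamma\geq1$. By \cite{EM}, $\gamma$ and $\gamma'$ are then joined by conjugations by simple elements, through braids with $\inf\geq1$. Every simple element left-divides such a braid, so these conjugations are rotations too.
\end{proof}

\section{Recovering the singularity from its category}
\label{Torelli}

\subsection{Rigid sequences}

By a \emph{sequence} we mean a list $\V=(V_1,\dots,V_n)$ of isotopy classes of simple closed curves, linearly independent in homology, on a compact connected oriented surface with non-empty boundary. A \emph{Hurwitz move} replaces adjacent entries $(V,V')$ by $(\tau_V^{-1}V',V)$, or does the reverse, where $\tau_V$ is the right-handed Dehn twist. If vanishing paths are listed anticlockwise then any two distinguished bases of vanishing cycles of a germ are related by Hurwitz moves and a diffeomorphism. A cyclic permutation of a sequence is also of this form.

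When the curves, in minimal position, have connected union, let $S(\V)$ be the subsurface they fill: a regular neighbourhood together with all complementary discs. It is unchanged by Hurwitz moves.

Two sequences of the same length are \emph{matched} if their pairwise geometric intersection numbers agree, and continue to do so when any series of Hurwitz moves is applied to both. Deleting the first entries of matched sequences gives matched sequences. We call $\V$ \emph{rigid} if its curves have connected union, $b_1(S(\V))=n$, and for every $\V'$ matched with $\V$ there is an orientation-preserving diffeomorphism $S(\V)\to S(\V')$ taking each $V_i$ to $V_i'$. Rigidity is invariant under Hurwitz moves and diffeomorphisms.

\begin{ex}
\label{Star}
A single curve is rigid. So is a sequence in which one curve meets each of three disjoint others exactly once. Indeed, a regular neighbourhood is an annulus with three annuli plumbed onto it, and the two cyclic orders are exchanged by a half turn which reverses the central curve. The curves span the homology of this neighbourhood, so it injects into that of the ambient surface and there are no complementary discs. The divide consisting of three lines gives such a distinguished basis for $x^3+y^3$.
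\end{ex}

\begin{lem}
\label{Leaf}
Let $(E,V_1,\dots,V_n)$ be a sequence with $(V_1,\dots,V_n)$ rigid. Suppose $E$ meets some $V_i$ once and misses the other $V_j$, and that $V_i$ meets the other $V_j$ at most once in total. Then $(E,V_1,\dots,V_n)$ is rigid.
\end{lem}
\begin{proof}
Let $S$ be the subsurface filled by the $V_j$. These curves span $\HH_1(S;\Q)$, so $E$ does not lie in $S$. It therefore meets $S$ in a single arc, which crosses $V_i$ once and misses the other curves. Such an arc is unique up to isotopy. To see this, note that $V_i$ forms a single edge of the graph $\bigcup V_j$, and that on either side of this edge the arc must run through a collar to $\partial S$.

The same holds for any matched sequence, so the diffeomorphism $S\to S'$ can be isotoped to identify the two arcs, and then extended over bands following $E$ and $E'$. The enlarged subsurface has $b_1=n+1$, so as in \cref{Star} it has no complementary discs.
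\end{proof}

\subsection{Baskets}

Let $P=b_1\cdots b_n$ be a word in the bands. Take a disc with $m$ disjoint intervals in its boundary, one for each vertex of the polygon. For each $k$ attach an untwisted band joining the intervals at the two ends of the chord $b_k$, arranging the attaching points in each interval anticlockwise in order of $k$. Let $V_k$ be the core of the $k$th band, closed up by a chord of the disc, and put $\V(P)=(V_1,\dots,V_n)$. This is an abstract version of one of Rudolph's baskets \cite{Rudolph}.

\begin{lem}
\label{BasketMoves}
The moves in \cref{Garside}(ii) preserve rigidity of $\V(P)$. Moreover, if $\V(bbP)$ is rigid then so is $\V(bbbP)$.
\end{lem}
\begin{proof}
The move $bP'\mapsto P'(\delta b\delta^{-1})$ is a cyclic permutation of the curves, and commuting two disjoint chords exchanges two disjoint curves. On the left of \eqref{eqBKL} the two curves $V$ and $V'$ cross once. Passing to the right slides the second band over the first, and the new curve is the resolution of $V\cup V'$ in which $V'$ turns left onto $V$. This is $\tau_V^{-1}V'$, so we have made a Hurwitz move.

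In $\V(bbbP)$ put $E_j=\tau_{V_1}^{-1}V_j$ for $j=2,3$. This curve runs over bands $1$ and $j$ and otherwise stays close to the boundary of the disc. Two Hurwitz moves give
\[
(V_1,V_2,V_3,V_4,\dots)\mapsto(E_2,V_1,V_3,V_4,\dots)\mapsto(E_2,V_3,E_3,V_4,\dots).
\]
In the last sequence $E_2$ meets only $E_3$, and $E_3$ meets only $E_2$ and $V_3$, once each. Deleting $E_2$ leaves a sequence Hurwitz equivalent to $\V(bbP)$, so \cref{Leaf} applies.
\end{proof}

\subsection{A basis of vanishing cycles}

Here the coordinates need not be transverse.

\begin{prop}
\label{Basket}
The germ $f$ has a distinguished basis of the form $\V(P)$, with $P\delta$ conjugate to $\beta_f$.
\end{prop}
\begin{proof}
We first make $f$ generic by $\mu$-constant deformations, which affect neither its distinguished bases nor $\beta_f$. Remove the $y^{m-1}$ term by a change of coordinates. If $m>2$, add a generic multiple of $x^Ny$ with $N$ large. The critical values $v_1(x),\dots,v_{m-1}(x)$ of $f(x,\cdot)$ are then distinct non-zero Puiseux series. Their orders $\alpha_j$ sum to $\mu+m-1$, and each exceeds $1$ because $v_j'$ is a value of $\partial_xf$.

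The Lyashko--Looijenga map, which sends a monic centred polynomial to its critical values, is finite, and is a covering where these values are distinct \cite{Looijenga}. We can therefore deform $f$ over the punctured $x$-disc so that each $v_j$ is multiplied by a constant near $1$, depending only on the Galois conjugacy class of its leading term. The deformed coefficients extend holomorphically over $x=0$, and the order of the discriminant is unchanged. We may thus assume that the ratio of two different leading terms is never a positive constant.

Now consider $f_\eps=f-\eps x$, where $\eps\to0$ along a generic ray, and put $u_j=v_j-\eps x$. The projection of $\Sigma=f_\eps^{-1}(0)$ to the $x$-disc is totally ramified over $0$. It is simply branched over the non-zero roots $x_1,\dots,x_\mu$ of the $u_j$. Fix one of these, $x_k$, and let it be a root of $u_j$. By genericity, along the limiting direction of $x_k$ we have for each $i\neq j$:
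\begin{itemize}
\item[$(*)$] either the leading term of $v_i/v_j$ is not positive real, or $v_i/v_j=1+\eta$ with $\eta\to0$ and the leading term of $\eta$ is not real.
\end{itemize}
Writing $x=tx_k$, we have $u_j=-\eps x_k\big(t-t^{\alpha_j}(1+o(1))\big)$. So $u_j$ has a critical point near the segment $[0,x_k]$, whose critical value $w_k$ is asymptotic to a positive multiple of $-\eps x_k$. These account for all $\mu$ critical points of $f_\eps$. The part of $u_j^{-1}[0,w_k]$ through the critical point is an arc $M_k$ from $0$ to $x_k$, which is $C^1$-close to the segment after rescaling.

By $(*)$, any other branch point $x_l$ with the same limiting direction as $x_k$ comes from a series with $v_i/v_j=1+\eta$. In this case both $x_l/x_k-1$ and $w_l/w_k-1$ are asymptotic to negative multiples of $\eta(x_k)$. Hence $M_k$ is isotopic to $[0,x_k]$ in the complement of the other branch points, and the $x_k$ and the $w_k$ have distinct arguments occurring in the same cyclic order. We number them anticlockwise and use the vanishing paths $[0,w_k]$.

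For non-zero $x$ in $M_k$, no $u_i(x)$ with $i\neq j$ lies on $[0,u_j(x)]$. Otherwise $v_i/v_j-1$ would have argument close to $0$, contrary to $(*)$. For $w$ on this segment, $f_\eps(x,\cdot)-w$ therefore has a well-defined pair of roots which merge as $w\to u_j(x)$. For fixed $w$ these pairs form a circle in $f_\eps^{-1}(w)$, and the circles sweep out the thimble over $[0,w_k]$. The vanishing cycle thus consists of the two lifts of $M_k$ which meet over $x_k$. The preimage in $\Sigma$ of a small disc around $0$ is a disc, and these lifts supply the cores of the bands of a basket.

It remains to see that the braid monodromy along $[0,x_k]$ is the band generator joining the same two sheets. For $x$ in the interior of this segment, $(*)$ shows that no $v_i(x)$ lies on the ray $[1,\infty)\cdot\eps x$. The preimage of the ray under $f(x,\cdot)$ thus consists of $m$ disjoint arcs from the roots of $f_\eps(x,\cdot)$ to infinity. As $x\to x_k$ two of their endpoints collide, along a path missing all of the arcs. As $x\to0$ the arcs become radial rays from the vertices of a regular polygon, so this path becomes a chord $b_k$. The monodromy around $0$ is $\delta$, and that around a large circle is $b_1\cdots b_\mu\delta$.
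\end{proof}

We conclude:

\begin{prop}
\label{Rigid}
Every distinguished basis of vanishing cycles of a plane curve singularity is rigid.
\end{prop}
\begin{proof}
It suffices to treat one basis for each germ. If $m=2$ then $P=b^\mu$. The cases $\mu\leq2$ follow from \cref{Star,Leaf}, and the rest from \cref{BasketMoves}.

For $m\geq3$, write $\delta_m$ for $\delta$. An element of the band monoid which is divisible by $\delta_m^2$ has a word beginning with $bb$, for any band $b$. By \cref{BasketMoves} and induction on the length of $P'$, if $\V(\delta_m^2)$ is rigid then so is every $\V(P'\delta_m^2)$.

We now apply \cref{Basket} and \cref{Garside}(ii) three times. The germ $y^3+x^3$ has braid $\delta_3^3$, so $\V(\delta_3^2)$ is rigid by \cref{Star}. Hence so is $\V(\delta_3^{m-1})$. The germ $y^m+x^3$ has braids $\delta_m^3$ and $\delta_3^m$ for its two coordinate projections, so $\V(\delta_m^2)$ is rigid as well. Finally, by \cref{FullTwist} any germ of multiplicity $m$ has a distinguished basis $\V(P'\delta_m^2)$.
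\end{proof}

\subsection{Exceptional objects and completing the proof}

Let $\Sigma$ be the graded Milnor fibre of $f$, and let $\mathcal{W}$ be its partially wrapped Fukaya category with one stop on each boundary component. By \cite[Theorem 4.3]{HKK}, the indecomposable objects of $\mathcal{W}$ correspond bijectively to isotopy classes of admissible graded curves, either arcs or loops, carrying indecomposable local systems.

The inclusion of the directed category of vanishing cycles gives a functor $\rho:\F(f)\to\mathcal{W}$. Poincar\'e duality in Floer cohomology \cite{SeidelHH} gives a long exact sequence
\begin{equation}
\label{eqLES}
\cdots\to\Hom^*(X,X')\to\Hom^*(\rho X,\rho X')\to\Hom^{1-*}(X',X)^\vee\to\cdots
\end{equation}
for all $X$ and $X'$ in $\F(f)$.

\begin{lem}
\label{Exceptional}
Let $(X_1,\dots,X_\mu)$ be any full exceptional collection in $\F(f)$.
\begin{enumerate}[(i)]
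\item Each $\rho X_i$ is a simple closed curve $C_i$ with a rank one local system, and the $C_i$ form a basis of $\HH_1(\Sigma)$.
\item For $i<j$ the geometric intersection number of $C_i$ and $C_j$ is $\dim\Hom^*(X_i,X_j)$.
\item Mutations of the collection induce Hurwitz moves on $(C_\mu,\dots,C_1)$.
\item The product $\tau_{C_1}\circ\dots\circ\tau_{C_\mu}$ is the monodromy of $f$, up to isotopy relative to $\partial\Sigma$.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{eqLES} the endomorphisms of $\rho X_i$ are $\HH^*(S^1)$, so it is indecomposable. It is built from closed curves, so its endomorphisms are unaffected by removing the stops, whereas those of an arc become zero or infinite-dimensional. It is therefore a loop. A loop with $s$ essential double points and an indecomposable local system of rank $r$ has endomorphisms of dimension $2r+2sr^2$, so $r=1$ and $s=0$ (compare \cite{AS}). Euler pairings with arcs show that $[C_i]$ is the class of $X_i$ in $K_0(\F(f))=\HH_1(\Sigma)$. This proves (i).

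For $i<j$, \eqref{eqLES} says that $\rho$ is an isomorphism on morphisms from $X_i$ to $X_j$. This gives (ii), since the Floer cohomology of non-isotopic curves has rank equal to their geometric intersection number. It also shows that $\rho$ takes mutations to spherical twists, which act on curves by Dehn twists \cite{SeidelBook}. This gives (iii).

For (iv), note that $\rho$ has a right adjoint $R$, because finite-dimensional modules over a directed category are perfect. Put $T=\Cone(\rho R\to\mathrm{id})$. Split the collection into initial and final segments, generating $\mathcal{A}_1$ and $\mathcal{A}_2$, and define $R_i$ and $T_i$ in the same way from $\rho|_{\mathcal{A}_i}$. For $L$ in $\mathcal{W}$ the cone of $R_2L\to RL$ lies in $\mathcal{A}_1$. Since $\rho$ preserves morphisms from $\mathcal{A}_1$ to $\mathcal{A}_2$, this cone is $R_1T_2L$. The octahedral axiom then gives $TL\cong T_1T_2L$, as in \cite{HLS}.

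By induction, $T$ acts on arcs as $\tau_{C_1}\circ\dots\circ\tau_{C_\mu}$. A mapping class is determined by its action on arcs whose ends avoid the stops, and $T$ does not depend on the collection. Taking a collection of thimbles identifies the product with the monodromy.
\end{proof}

\begin{proof}[Proof of \cref{Thm1}]
Germs of the same topological type are joined by a $\mu$-constant family \cite{Wall}, along which $\F$ is constant (see \cite{Keating}).

Conversely, let $\Phi:\F(g)\to\F(f)$ be an equivalence, and let $\V$ be a distinguished basis on $\Sigma_g$. Then $\Phi$ sends the corresponding thimbles to a full exceptional collection, and commutes with mutation. By \cref{Exceptional}(i)--(iii), applied to both germs, the resulting sequence $\V'$ on $\Sigma_f$ is matched with $\V$. \Cref{Rigid} gives a diffeomorphism $S(\V)\to S(\V')$ taking $\V$ to $\V'$.

Each of these subsurfaces maps isomorphically to its Milnor fibre on $\HH_1$, so its complement consists of collars. We obtain an orientation-preserving diffeomorphism $\Sigma_g\to\Sigma_f$, which intertwines the monodromies by \cref{Exceptional}(iv). The two Milnor open books of $S^3$ are therefore isomorphic, and so are their bindings.
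\end{proof}

\section{The shape of a divide}
\label{Divides}

From now on the coordinates are transverse, so $m$ is the multiplicity.

\subsection{Level spheres}

The next result says that the trunk of an algebraic link is at least $2m$. The argument draws on Ozawa's treatment of knots lying on surfaces \cite{Ozawa} and the winding number estimate for satellites in \cite{KWL}. The extra point is that a single level works for all branches at once.

\begin{prop}
\label{Trunk}
Let $L\subset S^3$ be the link of $f$. Let $h:S^3\to\R$ be a Morse function with two critical points which is not constant on any component of $L$. Then $|h^{-1}(c)\cap L|\geq2m$ for all $c$ in some open interval.
\end{prop}
\begin{proof}
\emph{Step 1: tori.} View $L$ as a closed braid over a small circle $|x|=r$. A singular branch has an expansion
\[
y=g(x)+ax^{q/p}+\cdots,
\]
where $g$ is a polynomial and $q/p$, in lowest terms, is the first non-integral exponent. A smooth branch can be written as $y=g(x)+x^q$, with $g$ analytic and $q$ larger than all Puiseux exponents and orders of contact; here we put $p=a=1$. In both cases $q\geq p$.

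To each branch associate the unknotted torus $T=\{|y-g(x)|=|a|r^{q/p}\}$, the $(p,q)$-curve $K=\{y=g(x)+ax^{q/p}\}$ on $T$, and a thin tube $N$ around $K$. The corresponding component of $L$ lies in $N$, with winding number $m'/p$, where $m'$ is the multiplicity of the branch. Any two of the tori are equal or disjoint, as are any two of the tubes, and each tube meets only its own torus. Two distinct tori are either nested or side by side. In either case they bound disjoint solid tori whose cores have non-zero linking number.

\emph{Step 2: adapting the tori to $h$.} Perturb each $N$ so that $h|_{\partial N}$ is Morse with distinct critical values. Its essential regular level curves are all parallel, and we claim that they are meridians. If $p>1$ this is because they lie on spheres, whilst every other essential curve on $\partial N$ is knotted. If $p=1$ we choose $N$ so thin that it has a level meridian.

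The Reeb graph of $h|_{\partial N}$ has a single cycle, whose generic points are these meridians. Lift this cycle to a curve $\lambda\subset\partial N$ which crosses each level meridian once and misses the inessential regular level curves. By twisting along a meridian, arrange that $\lambda$ has the same slope as $T\cap\partial N$. Now isotope $T$, in a small neighbourhood of $N$, so that it avoids the interior of $N$ and touches $N$ exactly along $\lambda$. Then $\lambda$ is a $(p,q)$-curve on $T$. Do this for every tube. Perturbing further, whilst retaining the tangency, we make $h$ Morse on the union of the tori $T$, with distinct critical values.

\emph{Step 3: a common level.} For a regular value $c$, let $e_T(c)$ be the rank of the image of $\HH_1(T\cap\{h\leq c\})$ in $\HH_1(T)$. It increases from $0$ to $2$ in steps of one, and equals $1$ exactly when the level contains an essential curve of $T$. When it is $0$, the part of $T$ above $c$ carries all of $\HH_1(T)$.

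We cannot have $e_T(c)=2$ and $e_{T'}(c)=0$, since the sphere $h^{-1}(c)$ would then separate two cycles with non-zero linking number. So just below the first value at which some $e_T$ reaches $2$, all of them equal $1$. Fix a generic such $c$, and put $S=h^{-1}(c)$.

\emph{Step 4: counting.} Fix a branch and an essential curve $\zeta\subset S\cap T$. It is unlinked from its parallel copy at a nearby level, so it is a meridian of one of the two sides of $T$. Its algebraic intersection number with $\lambda$ is therefore $\pm p$ or $\pm q$. The sign of each intersection records whether $h$ increases or decreases along $\lambda$. Hence $\zeta$ meets at least $p$ level meridians of $N$ which $\lambda$ crosses in the same direction.

Let $\Pi$ be the component of $S\setminus\operatorname{int}N$ containing $\zeta$. These $p$ meridians occur in $\partial\Pi$ with the same orientation. Since $\partial\Pi$ is null-homologous outside $N$, it contains at least $2p$ meridians. They bound disjoint discs in $S$, and each disc meets our component of $L$ at least $m'/p$ times. So $S$ meets this component at least $2m'$ times, and we sum over the branches.
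\end{proof}

\subsection{Folds}

Let $D$ be the divide of a real Morsification $f_t$. We take $f_t$ to be monic of degree $m$ in $y$, and draw $D$ in a rectangle with its ends on the vertical sides. After a small real linear change of coordinates, its vertical tangencies are simple and occur away from the nodes. We call them \emph{folds}, and may assume that the nodes and folds have distinct $x$-coordinates.

We use two standard facts \cite{AC,LS,FPST}. First, if $D$ has $n$ nodes and consists of $a$ immersed arcs and some immersed circles, then $\mu=2n-a+1$, and this is the number of vertices of $Q(D)$. Second, when $D$ is drawn in the unit disc, the link of $f$ is isotopic to
\[
L(D)=\{(z,v):z\in D,\ v\in T_zD,\ |z|^2+|v|^2=1\}\subset S^3.
\]

\begin{prop}
\label{Shape}
Some vertical line meets $D$ transversely in $m$ points. All zeros of the discriminant of $f_t$ are real, and come from nodes and folds of $D$. As one moves away from this line in either direction, the number of real points drops by two at each fold.
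\end{prop}
\begin{proof}
Extend the ends of $D$ horizontally to the boundary of a round disc, and apply \cref{Trunk} to $L(D)$, with $h$ the $x$-coordinate of $z$. A generic level meets $L(D)$ twice for each point of $D$ on the corresponding vertical line. This proves the first claim.

By Rolle's theorem there are then at least $m-a$ folds. A fold contributes a simple zero to the discriminant and a node a double zero, so together they contribute at least $2n+m-a=\mu+m-1$ zeros. This is the total number. Hence there are no other zeros, and each fold is the only one between two consecutive intersections of a component of $D$ with the line. The folds to the right of the line are therefore maxima of $x$, and those to the left are minima.
\end{proof}

\subsection{A positive word}
\label{Word}

The vertical lines through the nodes and folds cut the rectangle into \emph{slabs}. Call the slab containing the line of \cref{Shape} the \emph{middle} slab. Of two adjacent slabs, the one nearer to the middle is \emph{inner} and the other is \emph{outer}. In a slab with $k$ strands, we number the strands upwards and regard $\Br_k$ as acting on the central $k$ strands of $\Br_m$. Define words in $\Br_k$ by
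\[
v_i=(\sigma_1\cdots\sigma_{i-1})(\sigma_{k-1}\cdots\sigma_{i+1})\quad\text{and}\quad u_i=v_i\sigma_i,
\]
and let a bar denote reversal of words. Then
\begin{equation}
\label{eqDelta}
\Delta_k=\bar u_{k-i}\,\Delta_{k-2}\,v_i,
\end{equation}
since the right-hand side has length $k(k-1)/2$ and reverses the order of the strands.

We build a positive word $\gamma_R$ by starting with $\Delta_k$ in the rightmost slab and moving inwards to the middle. On entering a slab with $k$ strands, past a node or fold involving strands $i$ and $i+1$, we make the replacement
\[
\gamma\mapsto\sigma_{k-i}\,\gamma\,\sigma_i\quad\text{(node)}\qquad\text{or}\qquad\gamma\mapsto\bar u_{k-i}\,\gamma\,u_i\quad\text{(fold)}.
\]
Define $\gamma_L$ in the same way from the left. Put $\gamma(D)=\gamma_R\gamma_L^*$, where $*$ replaces each generator $\sigma_j$ of $\Br_m$ by $\sigma_{m-j}$. The following extends the rule of Couture--Perron \cite{CP} to divides whose folds may be trapped behind other strands.

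\begin{prop}
\label{Conjugate}
The braid $\gamma(D)$ is conjugate to $\Delta^2\beta_f$.
\end{prop}
\begin{proof}
For a real base point in a slab of the right half, let $\beta$ be the braid monodromy of $f_t$ around all zeros of the discriminant to its right. We show by induction that $\beta$ is supported in a thin neighbourhood of the real $y$-axis, so lies in $\Br_k$, and that $\Delta_k\beta$ is the word built so far. In the rightmost slab $\beta$ is trivial. Within a slab the non-real roots stay off the axis, and passing a node replaces $\beta$ by $\sigma_i\beta\sigma_i$.

Passing a fold replaces $\beta$ by $\kappa\beta\kappa^{-1}\sigma_i$. Here $\kappa$ is the anticlockwise quarter turn which takes root $i$ below the axis and root $i+1$ above it. Sliding these two roots horizontally to the left and right ends respectively commutes with $\beta$, and turns $\kappa$ into $v_i^{-1}$. The new braid is thus $v_i^{-1}\beta u_i$, and \eqref{eqDelta} completes the induction.

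The substitution $x\mapsto-x$ deals with the left half. So $\beta_f$ is conjugate to $\beta_R\beta_L$, where $\Delta\beta_R=\gamma_R$ and $\beta_L\Delta=\Delta^{-1}\gamma_L\Delta=\gamma_L^*$.
\end{proof}

\section{Cluster tori}
\label{Tori}

\subsection{Closed chains of flags}

For a positive word $\gamma=\sigma_{i_1}\cdots\sigma_{i_l}$, consider chains $F_0,F_1,\dots,F_l=F_0$ of complete flags in $\C^m$ in which $F_{j-1}$ and $F_j$ differ exactly in dimension $i_j$. Let $Z(\gamma)$ be the variety of such chains together with a \emph{decoration} of $F_0$, meaning a non-zero vector in each graded piece. The graded pieces of consecutive flags are canonically identified, up to a transposition, so decorations can be transported along the chain. The flags along a reduced subword are determined by those at its ends. Hence braid relations and cyclic rotations induce $\mathrm{GL}_m$-equivariant isomorphisms between the $Z(\gamma)$.

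Using \cref{FullTwist}, fix a positive word $\beta$ which is conjugate to $\beta_f$ and contains a full twist. A chain for $\beta\Delta\Delta$ has a flag $F_*$ between the two copies of $\Delta$, which is transverse to $F_0$. Normalising this pair gives $Z(\beta\Delta\Delta)=\mathrm{GL}_m\times Y$. Here $Y$ is the variety of chains of type $\beta$ which start at the standard flag and end at a flag transverse to the opposite flag $F_*$. It is the complement of a hypersurface in $\C^{\mu+m-1}$, so $\C[Y]$ is factorial.

This variety is a double Bott--Samelson cell, and we use the following known result.

\begin{thm}[{\cite{SW}, see also \cite{CGGLSS}}]
\label{SW}
The ring $\C[Y]$ is a skew-symmetric cluster algebra with $\mu$ mutable variables and $m-1$ invertible frozen variables. One of its cluster tori is the locus where every flag along $\beta$ is transverse to $F_*$.
\end{thm}

By \cite[Theorem 1.3]{GLS}, the mutable cluster variables are irreducible, and the units are the scalar multiples of Laurent monomials in the frozen variables. We write $\doteq$ for equality up to a unit.

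Let $p$ be a mutable variable of a seed, with exchange relation $pp'=M$, and let $R$ be the Laurent polynomial ring on the other variables of the seed. By the Laurent phenomenon, inverting these other variables in $\C[Y]$ gives
\[
R'=R[p^{\pm1}]\cap R[p'^{\pm1}]=R[p,p']/(pp'-M).
\]

\begin{rmk}
\label{Columns}
We have $pR'\cap R=MR$. So a cluster, given only up to units, determines each column of the mutable part of its exchange matrix up to sign.
\end{rmk}

\begin{lem}
\label{Neighbour}
Let $\T$ be a cluster torus, and let $\T'\subset Y$ be an open subset isomorphic to a torus. If $\T'\setminus\T$ is empty then $\T'=\T$. If it is irreducible then $\T'$ is the cluster torus obtained from $\T$ by one mutation.
\end{lem}
\begin{proof}
Counting units, the complement of any open torus in $Y$ is a divisor with exactly $\mu$ components. This proves the first claim.

In the second case $\T'$ meets exactly one component $\{p=0\}$ of $Y\setminus\T$. Its complement consists of the other $\mu-1$ components and one further divisor $\{q=0\}$, with $q$ prime. The coordinate ring of a torus is generated by its units, so $R'[q^{-1}]=R[q^{\pm1}]$. Tensoring with the fraction field $\mathbb{K}$ of $R$ and comparing units gives $q\in\mathbb{K}p^{\pm1}$. Thus $q$ lies in $Rp$ or $Rp'$, and being prime it is associate in $R'$ to $p$ or $p'$. It is not associate to $p$, so $\T'$ is the mutated torus.
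\end{proof}

\subsection{Sweeps}

Let $\gamma$ be any positive word conjugate to $\beta\Delta^2$, and let $l$ be its length. By \cref{Garside}(i) we may choose a series of braid relations and rotations which identifies $Z(\gamma)$ with $\mathrm{GL}_m\times Y$.

View the letters of $\gamma$ as the edges of a polygon, with the flags at its vertices. A \emph{sweep} is a chain of intervals $I_0\subset I_1\subset\dots\subset I_l$ in the boundary of the polygon, with $I_j$ containing $j$ edges. Let $w_j\in S_m$ be the relative position of the two flags at the ends of $I_j$, so that $w_0=w_l=e$. The sequence $(w_j)$ stratifies $Z(\gamma)$, and hence $Y$. The \emph{chart} of the sweep is the dense open stratum of $Y$. This is a version for closed chains of Deodhar's decomposition \cite{Deodhar}, and of the double-ended constructions for braid varieties in \cite{CGGLSS,GLSS}.

\begin{prop}
\label{Sweeps}
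The chart of every sweep is a cluster torus of $Y$.
\end{prop}
\begin{proof}
We first show that the chart $\T$ is a torus. Extending an interval by one edge chooses a new flag from an affine line. Let $s$ be the corresponding simple reflection, acting on the appropriate side of $w_j$. If $s$ lengthens $w_j$ then every choice gives the longer element. Otherwise one choice gives the shorter element, and the remaining $\C^*$ of choices leave $w_j$ unchanged. So once the decorated flag at $I_0$ is fixed, a stratum with $a$ ascents is an iterated bundle with $a$ fibres $\C$ and $l-2a$ fibres $\C^*$. Inductively each base is affine with trivial Picard group, so the stratum is $\C^a\times(\C^*)^{l-2a}$.

The stabiliser of a decorated flag is unipotent of dimension $N=m(m-1)/2$. The chains with this flag fixed therefore form a trivial $\C^N$-bundle over the affine variety $Y$, and $\dim Y=l-2N$. Comparing dimensions for the open stratum gives $a=N$ and
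\[
\T\times\C^N\cong(\C^*)^{\dim Y}\times\C^N.
\]
The projection to $(\C^*)^{\dim Y}$ is constant on affine spaces, so it factors through $\T$. The resulting map has a section, which is a closed embedding between irreducible varieties of equal dimension. Hence $\T$ is a torus.

Next suppose that two sweeps, with charts $\T$ and $\T'$, differ only in $I_j$. Both charts lie in the locus where all of the other positions are generic. Since $w_{j-1}$ leaves at most two possibilities for $w_j$, this locus consists of $\T$ and at most one further stratum. So $\T'\setminus\T$ is empty or irreducible, and by \cref{Neighbour} if $\T$ is a cluster torus then so is $\T'$. A sweep is a sequence of intervals $[a_j,a_j+j]$ with $a_j-a_{j+1}\in\{0,1\}$, and any two such sequences are connected by changing one term at a time. If one sweep of a cyclic word gives a cluster torus, then all of them do.

Finally, this property is preserved by braid relations. Indeed, take a sweep which begins by covering the subword involved. Since the subword is reduced, the positions inside it are constant, and the chart is unchanged by the relation. For $\beta\Delta\Delta$, the sweep with one end fixed at $F_*$ gives the torus in \cref{SW}.
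\end{proof}

\section{The quiver of a divide}
\label{Quiver}

\subsection{Functions attached to regions and nodes}

By \cref{Conjugate} we can apply \cref{Tori} to $\gamma(D)$. A chain of this type amounts to a pair of flags $(A,B)$ for each slab. In a slab with $k$ strands they agree outside a central $k$-dimensional subquotient, and we regard them as flags in this subquotient. They are transverse in the two extreme slabs. If $(A,B)$ and $(A',B')$ belong to adjacent outer and inner slabs, then $A'$ and $B'$ are obtained from $A$ and $B$ by $\sigma_i$ and $\sigma_{k-i}$ at a node, and by $u_i$ and $u_{k-i}$ at a fold.

The strands cut a slab into \emph{gaps}, numbered $0,\dots,k$ from below. Let $a_1,\dots,a_k$ and $b_1,\dots,b_k$ be the transported decorations of $A$ and $B$. To gap $j$ we attach the function
\[
d_j=\frac{a_1\wedge\dots\wedge a_j\wedge b_1\wedge\dots\wedge b_{k-j}}{a_1\wedge\dots\wedge a_k}\in\C[Y].
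\]
It is a unit if $j$ is $0$ or $k$, or if the slab is extreme. We compare the functions $d_j$ of an outer slab with the functions $d_j'$ of the adjacent inner slab.

At a node we have $d_j'\doteq d_j$ for $j\neq i$. Let $\nu$ and $\nu'$ be the analogues of $d_i$ for the mixed pairs $(A',B)$ and $(A,B')$. The three-term Pl\"ucker relation reads
\begin{equation}
\label{eqPlucker}
\nu\nu'=c_1\,d_id_i'+c_2\,d_{i-1}d_{i+1},
\end{equation}
where $c_1$ and $c_2$ are units.

At a fold, work in the $k$-dimensional subquotient of the inner slab. The outer flags have bases of the form $(e,a_1,\dots,a_{k-2},e')$ and $(e,b_1,\dots,b_{k-2},e')$, where the $a_j$ and the $b_j$ span the same subspace. The possible flags $A'$ are given by
\begin{equation}
\label{eqFold}
\big(a_1+{*}e,\ \dots,\ a_{i-1}+{*}e,\ \ e'+{*}e+\textstyle\sum_{j\geq i}{*}a_j,\ \ e,\ a_i,\ \dots,\ a_{k-2}\big),
\end{equation}
with arbitrary coefficients $*$. The same holds for $B'$, with $b$ and $k-i$ in place of $a$ and $i$. Hence $d_j'\doteq d_j$ for $j<i$ and $d_j'\doteq d_{j-2}$ for $j>i$.

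In both cases, gaps which run into each other carry the same function up to a unit. We therefore obtain a function $p_R$ for each region $R$, whilst gaps outside the regions carry units. For each node $n$ choose one of $\nu$ and $\nu'$, call it $p_n$, and call the other $p_n'$.

These choices determine a sweep. It starts by covering the half twist of the rightmost slab, and then passes through the pairs $(A,B)$ of all the slabs from right to left. At each node it goes via the chosen mixed pair. The order of the remaining steps is immaterial.

\subsection{These functions form a cluster}

\begin{lem}
\label{Arcs}
For each vertex $v$ of $Q(D)$ there is a $\C[[t]]$-point of $Y$ at which $p_v$ has order $1$ and every other $p_{v'}$ has order $0$.
\end{lem}
\begin{proof}
We construct the flags on each half of $D$, working inwards from a transverse pair in the extreme slab. We arrange that $d_j$ has order $1$ if gap $j$ lies in $v$, and order $0$ otherwise. Adjacent gaps have opposite signs, so they never both lie in $v$.

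At a node, $A'$ and $B'$ each depend on one affine parameter. Varying the first changes $\nu$ by an arbitrary multiple of $d_i$. Varying the second changes $d_i'$ by an arbitrary multiple of $\nu$. By symmetry suppose that $p_n=\nu$. If $d_i$ has order $0$ then we can give $\nu$ the required order. If $d_i$ has order $1$ then $\nu$ has order $0$ by \eqref{eqPlucker}, as required. When $\nu$ has order $0$ we can then give $d_i'$ the required order. When $\nu$ has order $1$, the vertex $v$ is this node, and $d_i'$ has order $0$ by \eqref{eqPlucker}.

At a fold we need only control $d_i'$. Varying the coefficient of $e$ in the $i$th vector of \eqref{eqFold} changes $d_i'$ by an arbitrary multiple of $d_{i-1}$. This suffices if $d_{i-1}$ has order $0$. Otherwise gap $i-1$ of the outer slab lies in $v$. Then $2\leq i\leq k-2$, the function $d_i$ has order $0$, and we need $d_i'$ to have order $0$. Take the $i$th vector of $A'$ to be $e'+a_i$, take the $(k-i-1)$th vector of $B'$ to be $b_{k-i-1}+e$, and set all other coefficients to zero. Then $d_i'\doteq d_i$.

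It remains to glue the two halves in the middle slab. If $j<j'$ are consecutive indices at which the function $d$ has order $0$, then $j'-j\leq2$, and $\C[[t]]^m$ is the direct sum of the blocks $A_{j'}\cap B_{m-j}$. In a block of rank two the flags give two lines, which are spanned by $(1,0)$ and $(1,t)$ in a suitable basis. So the orders of the $d_j$ determine the pair $(A,B)$ up to $\mathrm{GL}_m(\C[[t]])$, and we can translate one half to match the other.
\end{proof}

\begin{prop}
\label{Cluster}
For any choices at the nodes, the $p_v$ are, up to units, the mutable variables of a cluster of $\C[Y]$. Changing the choice at a node $n$ is mutation at $p_n$.
\end{prop}
\begin{proof}
By \cref{Arcs} none of the $p_v$ is identically zero. So the pairs of flags which define them are generically transverse in their subquotients, and the $p_v$ are nowhere zero on the chart of the sweep. This chart is a cluster torus by \cref{Sweeps}. Each $p_v$ is therefore a unit times a monomial, with non-negative exponents, in its $\mu$ mutable variables.

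By \cref{Arcs}, for each $v$ one of these variables divides $p_v$ exactly once and divides no other $p_{v'}$. Since $Q(D)$ has $\mu$ vertices this accounts for all of the variables, which proves the first claim.

By \eqref{eqPlucker} the product $p_np_n'$ is a Laurent polynomial in the other variables, so $p_n'$ is not associate to $p_n$. The two charts thus differ by one divisor, and the second claim follows from \cref{Neighbour}.
\end{proof}

\subsection{The arrows and completing the proof}

Let $(b_{vv'})$ be the mutable part of the exchange matrix of this cluster. By \cref{Cluster}, \eqref{eqPlucker} is the exchange relation at a node $n$, up to a unit. Its two monomials record the two pairs of opposite corners at $n$. So there are no arrows between nodes, and the arrows at $n$ are those of $Q(D)$, possibly all reversed. By mutating at the nodes where they are reversed, we fix the choices so that all arrows at all nodes agree with $Q(D)$.

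The arrows between regions are now forced by a symmetry. Let $(b'_{vv'})$ be the result of mutating at every node. Replace $(A,B)$ by the annihilator flags $(B^\perp,A^\perp)$ in every slab, dualising and transporting the decorations. Duality exchanges $\sigma_i$ with $\sigma_{k-i}$ and $u_i$ with $u_{k-i}$, so this defines an automorphism of $Y$. It preserves the zero locus of each $p_R$, and exchanges those of $p_n$ and $p_n'$. By \cref{Columns}, each column of $b'$ therefore agrees with the corresponding column of $b$ up to sign.

If $D$ is an embedded circle then $Q(D)$ has one vertex and there is nothing to prove. Otherwise every region $R$ has a corner at some node $n$, and $b'_{nR}=-b_{nR}\neq0$. So the sign is negative, and $b'_{RR'}=-b_{RR'}$ for all regions $R$ and $R'$.

If $R$ and $R'$ have the same label then mutation at the nodes does not change $b_{RR'}$, so it vanishes. If $R$ is $\ominus$ and $R'$ is $\oplus$ then
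\[
b'_{RR'}=b_{RR'}+\sum_nb_{Rn}b_{nR'}.
\]
Each summand counts the ends at $n$ of the edges which separate $R$ from $R'$. The sum is thus $2e$, where $e$ is the number of these edges, and $b_{R'R}=e$. We arrive at:

\begin{thm}
\label{SeedThm}
For every real Morsification of $f$, with divide $D$, the quiver $Q(D)$ is the mutable part of the quiver of a seed of $\C[Y]$.\hfill$\qed$
\end{thm}

\begin{proof}[Proof of \cref{Thm2}]
By \cref{FullTwist} we can use the same word $\beta$, and hence the same cluster algebra $\C[Y]$, for both germs. By \cref{SeedThm}, $Q(D)$ and $Q(D')$ come from two of its seeds.
\end{proof}

\end{document}
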